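\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Rcal}{\mathcal R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Modular Jacobians, twisted Hecke traces and the growth of the $p$-rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be a fixed odd prime. We prove that the $p$-rank of the modular Jacobian $J_0(N)$ tends to infinity with $N$, at least as fast as $\log N/\log\log N$. The proof uses the recent zero-free half-plane for Dedekind zeta functions. Without that input, we show that for $p\geq 5$ every large squarefree level prime to $p$ carries a $p$-ordinary newform of weight two, and that the $p$-rank grows like a power of the level in every tower $X_0(q^a)$ with $q\neq p$.
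\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the number of $p$-ordinary cusp forms of weight two, when the prime $p$ is fixed and the level grows.

The archimedean counterpart of this question is well understood. Serre \cite{Serre97} showed that the eigenvalues of $T_p$ on $S_2(\Gamma_0(N))$ equidistribute as $N\to\infty$. Using equidistribution, Kumar, Mondal, Ross and Xue \cite{KMRX} recently proved that $J_0(N)$ is supersingular modulo $p$ for only finitely many $N$, all bounded by a power of $p$. Their argument produces a Frobenius slope different from $1/2$, but not a slope equal to $0$. Ordinary forms have instead been found through congruences with explicit forms: Eisenstein series, when $N$ is prime and $p$ divides the numerator of $(N-1)/12$ \cite{Mazur}, and dihedral forms, when $p=2$ \cite{KM}. For odd $p$, as far as we know, it was open whether every large level has even one ordinary form.

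For $N$ prime to $p$, let
\[
 \gamma_p(N)\ :=\ \dim_{\F_p}J_0(N)(\overline{\F}_p)[p]
\]
be the \emph{$p$-rank}, or Hasse--Witt invariant, of $X_0(N)$. It is the number of eigenvalues of $T_p$ on $S_2(\Gamma_0(N))$ that are $p$-adic units, and also the rank of the maximal pro-$p$ quotient of the fundamental group of $X_0(N)_{\overline{\F}_p}$. Its behaviour for fixed $N$ and varying $p$ was studied by Bayer and Gonz\'alez \cite{BG}. Our main result is that, for fixed $p$, it tends to infinity.

\begin{theorem}\label{thm:main}
Let $p$ be an odd prime. There is a constant $c=c(p)>0$ such that
\[
 \gamma_p(N)\ \geq\ c\,\frac{\log N}{\log\log N}
\]
for every sufficiently large $N$ prime to $p$. If moreover $N$ is prime and $N\not\equiv1\pmod p$, then the $p$-ordinary newforms in $S_2(\Gamma_0(N))$ give rise to at least $c\log N$ pairwise non-isomorphic Galois representations over $\overline{\F}_p$.
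\end{theorem}

The proof is based on the trace of $T_n$ composed with the Fricke involution. For prime $N$ and $n<N/4$, the geometric side of this trace contains a single class number. The behaviour of that class number under $n\mapsto nm^2$ is explicit, and it cannot be reproduced by a small number of eigensystems modulo $p$ unless the trace vanishes to high $p$-adic precision. We rule out this vanishing in two steps. A theorem of Mazur shows that the Eisenstein eigensystem does not cancel from the trace, and the Chebotarev density theorem then provides a small $n$ at which the trace can be seen not to vanish.

Our second result does not use the Chebotarev theorem, and gives stronger bounds in several situations.

\begin{theorem}\label{thm:elementary}
Let $p$ be an odd prime.
\begin{enumerate}
\item[(i)] If $p\geq5$, then $S_2(\Gamma_0(N))$ contains a $p$-ordinary newform for every sufficiently large squarefree $N$ prime to $p$, and for every prime $N>324\,p$.
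\item[(ii)] If $p\geq5$, there is $c=c(p)>0$ with the following property. Let $N$ be squarefree, prime to $p$ and sufficiently large, and suppose that $p$ does not divide the class number of $\Q(\sqrt{-Np})$. Then $S_2(\Gamma_0(N))$ contains at least $cN^{1/4}/\log N$ pairwise incongruent $p$-ordinary newforms.
\item[(iii)] For every prime $q\neq p$ there is $\eta=\eta(p,q)>0$ such that $\gamma_p(q^a)\geq q^{\eta a}$ for all sufficiently large $a$.
\end{enumerate}
\end{theorem}

By the Jacquet--Langlands correspondence, (i) implies that for $p\geq5$ the Shimura curve over $\Q$ of discriminant $D$ has positive $p$-rank for all large $D$ prime to $p$.

These results have the following limitations.
\begin{enumerate}
\item Theorem \ref{thm:main} depends on the existence of a zero-free half-plane common to all Dedekind zeta functions, which is at present available in preprint form \cite{CT,Liu}. We use it only through the bound on the least prime stated as Theorem \ref{thm:cheb}. Theorem \ref{thm:elementary} is independent of it.
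\item One expects $\gamma_p(N)$ to be a positive proportion of the genus. We do not prove this. With the range $n<N/4$, our argument cannot go beyond $N^{1/4}$.
\item The twisted trace sees the difference between the two Fricke eigenspaces, so we obtain no bound for either eigenspace separately.
\end{enumerate}

The prime $p=2$ is excluded throughout, because the quadratic form of Lemma \ref{lem:nu} degenerates modulo $2$. For that prime we refer to \cite{KM}.

\section{Ordinary eigenforms and signed multiplicities}

This section fixes notation and describes the spectral side of the twisted trace modulo powers of $p$.

\paragraph{Notation:} We fix an odd prime $p$ and a prime of $\overline{\Q}$ above it, with residue field $\F=\overline{\F}_p$. We write $\Ocal$ for the ring of Witt vectors of $\F$, and $[x]\in\Ocal$ for the Teichm\"uller lift of $x\in\F$. The level $N$ is always prime to $p$. The sum and the number of the divisors of $n$ are $\sigma(n)$ and $\tau(n)$. Implied constants may depend on $p$, unless they are said to be absolute.

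\subsection{Hecke operators and the $p$-rank}

Let $\T$ be the polynomial ring over $\Z$ in the symbols $T_\ell$, for primes $\ell\nmid N$. It has the usual basis $T_n$, $(n,N)=1$, with
\begin{equation}\label{eq:hecke}
 T_mT_n=\sum_{d\mid(m,n)}d\,T_{mn/d^2}.
\end{equation}
In particular $T_{p^j}\equiv T_p^j\pmod{p\T}$. For $T\in\T$, let $|T|$ be the largest $n$ such that $T_n$ occurs in $T$. Then $|TT'|\leq|T|\,|T'|$. The map $T_n\mapsto\sigma(n)$ is a ring homomorphism $\sigma\colon\T\to\Z$, and we denote its reduction by $\bar\sigma\colon\T\to\F$.

The ring $\T$ acts on $S=S_2(\Gamma_0(N))$ and commutes with the Fricke involution $W$. Choose a basis $f_1,\dots,f_g$ of simultaneous eigenvectors. Let $w_i=\pm1$ be the eigenvalue of $W$ on $f_i$, and let $\lambda_i\colon\T\to\F$ be the reduction of its system of Hecke eigenvalues. We call a homomorphism $\lambda\colon\T\to\F$ \emph{ordinary} if $\lambda(T_p)\neq0$. For example, $\bar\sigma$ is ordinary. By the Eichler--Shimura relation, the characteristic polynomial of Frobenius on $J_0(N)_{\F_p}$ is $\det(x^2-T_px+p\mid S)$. Hence
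\[
 \gamma_p(N)=\#\{i:\lambda_i\text{ is ordinary}\}.
\]
A newform $f$ of level $M\mid N$ contributes to $S$ the span of the forms $f(dz)$, $d\mid N/M$. Writing $\gamma_p^{\rm new}(M)$ for the number of ordinary newforms of level $M$, we therefore have
\begin{equation}\label{eq:old}
 \gamma_p(N)=\sum_{M\mid N}\tau(N/M)\,\gamma_p^{\rm new}(M).
\end{equation}
In particular $\gamma_p(N)\geq\gamma_p(M)$ whenever $M\mid N$.

\begin{definition}
The \emph{twisted trace} of $T\in\T$ is the integer
\[
 \Theta(T):=\sigma(T)-\tr(WT\mid S).
\]
The \emph{signed multiplicity} of a homomorphism $\lambda\colon\T\to\F$ is the integer
\[
 c(\lambda):=\delta_{\lambda,\bar\sigma}-\sum_{i:\ \lambda_i=\lambda}w_i .
\]
We let $\Sigma$ be the finite set of ordinary $\lambda$ with $c(\lambda)\neq0$.
\end{definition}

\begin{lemma}\label{lem:sigma}
\begin{enumerate}
\item[(i)] We have $\sum_{\lambda\in\Sigma}|c(\lambda)|\leq\gamma_p(N)+1$.
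\item[(ii)] If $N$ is squarefree, the oldforms contribute $0$ to every $c(\lambda)$.
\item[(iii)] The set $\Sigma$ is stable under $\Gal(\F/\F_p)$. The image of $\T$ in $\prod_{\lambda\in\Sigma}\F$ has dimension at most $\#\Sigma$ over $\F_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is clear. For (ii), let $f$ be a newform of level $M\mid N$ with $M\neq N$. The ring $\T$ acts by scalars on the span of the $f(dz)$, and $W$ takes $f(dz)$ to a multiple of $f(d'z)$, where $dd'=N/M$. Since $N/M$ is not a square, $W$ has trace zero on this span.

For (iii), the operators $W$ and $T_n$ are defined over $\Q$, so $c(\lambda)$ is constant on Galois orbits. If the orbit of $\lambda$ has $e$ elements, then $\lambda$ takes values in $\F_{p^e}$, and $\lambda(T)$ determines the value at $T$ of every member of the orbit. Each orbit thus contributes at most its cardinality to the dimension.
\end{proof}

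\subsection{The twisted trace modulo powers of $p$}

The reduction of $\Theta$ modulo $p$ does not see signed multiplicities that are divisible by $p$. To detect them we take $p$-th powers. The congruence between power sums used below is classical; Anni, Ghitza and Medvedovsky \cite{AGM} developed it as a way of recovering modular Hecke modules from traces.

\begin{lemma}\label{lem:power}
Let $n$ be a multiple of $p$ that is prime to $N$, let $T\in T_n\T$, and let $k\geq0$. Then
\[
 \Theta(T^{p^k})\ \equiv\ \sum_{\lambda\in\Sigma}c(\lambda)\,[\lambda(T)]^{p^k}\pmod{p^{k+1}\Ocal}.
\]
\end{lemma}

\begin{proof}
Suppose that $F(x)=\prod_i(1-\alpha_ix)$ and $G(x)=\prod_i(1-\beta_ix)$ lie in $\Ocal[x]$ and are congruent modulo $p$. Then $F/G\in1+px\,\Ocal[[x]]$, and so $\log(F/G)\in p\,\Ocal[[x]]$. The coefficient of $x^m$ in this logarithm is $-\frac1m\sum_i(\alpha_i^m-\beta_i^m)$. Taking $m=p^k$, we find
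\[
 \sum_i\alpha_i^{p^k}\equiv\sum_i\beta_i^{p^k}\pmod{p^{k+1}\Ocal}.
\]
Let $S^\pm$ be the eigenspaces of $W$. We apply this to
\[
 F=\det(1-xT\mid S^{\pm})\in\Z[x],\qquad G=\prod_{i:\ w_i=\pm1}(1-[\lambda_i(T)]x),
\]
and to $F=1-\sigma(T)x$, $G=1-[\bar\sigma(T)]x$. The three congruences combine to give the formula, with the sum extended over all $\lambda$. If $\lambda$ is not ordinary, then $\lambda(T_n)=0$ because $p\mid n$, and hence $\lambda(T)=0$.
\end{proof}

\section{The twisted trace and class numbers}

We now turn to the geometric side. The goal is Proposition \ref{prop:key}, which converts one non-vanishing value of $\Theta$ into a lower bound for $\#\Sigma$. Throughout this section, $N$ is not a perfect square.

\subsection{The trace formula in a short range}

Let $H(D)$ be the Hurwitz class number, with the convention that $H(D)=0$ when $D$ is a positive rational number such that $-D$ is not a discriminant. If $-D$ is a discriminant whose conductor is not divisible by the prime $r$, the class number formula for quadratic orders gives
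\begin{equation}\label{eq:H}
 H(Dr^{2j})=\Big(\sigma(r^j)-\Big(\frac{-D}{r}\Big)\sigma(r^{j-1})\Big)H(D)\qquad(j\geq1).
\end{equation}
If $r$ is odd, $D$ is integral at $r$, and $-D$ is not a discriminant, then $H(Dr^{2j})=H(D)=0$.

The trace formula for Hecke operators composed with Atkin--Lehner involutions is due to Skoruppa and Zagier \cite{SZ}. We use it in the form given by Popa \cite[Theorem 4]{Popa}. In weight two and for $(n,N)=1$, it reads
\begin{equation}\label{eq:popa}
 \tr(WT_n\mid S)=\sigma(n)-\frac12\sum_{\substack{t^2\leq4Nn\\ N\mid t}}\ \sum_{u\mid N}\mu(u)\,H\Big(\frac{4Nn-t^2}{u^2}\Big)-\frac{\varphi(N)}{2N}\sum_{\substack{ad=Nn\\ N\mid a+d}}\min(a,d).
\end{equation}

\begin{lemma}\label{lem:trace}
If $(n,N)=1$ and $4n<N$, then
\[
 \Theta(T_n)=\frac12\sum_{u\mid N}\mu(u)\,H(4Nn/u^2).
\]
\end{lemma}

\begin{proof}
Since $4Nn<N^2$, only $t=0$ occurs in \eqref{eq:popa}. Let $q$ be a prime dividing $N$ to an odd power $e$. If $ad=Nn$, then $a$ and $d$ have different $q$-adic valuations, with sum $e$, and so $q^e\nmid a+d$. The last sum in \eqref{eq:popa} is therefore empty.
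\end{proof}

\subsection{Factorization at auxiliary primes}

\paragraph{Notation:} Fix $n$ prime to $N$ and divisible by $p$, and a finite set $\Rcal$ of primes not dividing $2Nn$. For $r\in\Rcal$, put
\[
 \chi_r:=\Big(\frac{-Nn}{r}\Big)\in\{\pm1\}.
\]

Let $\T_\Rcal\subset\T$ be the subring with basis $T_{m^2}$, where $m$ runs over the positive integers whose prime factors lie in $\Rcal$. Define a linear form $\nu\colon\T_\Rcal\to\Z$ by
\[
 \nu(T_{m^2}):=\prod_{r^j\parallel m}\big(\sigma(r^j)-\chi_r\,\sigma(r^{j-1})\big).
\]
Thus $\nu(1)=1$, and $\nu$ is multiplicative on elements that involve disjoint sets of primes. Finally, set
\[
 Q_1:=1,\qquad Q_r:=T_{r^2}-(r+1-\chi_r)\quad(r\in\Rcal).
\]

\begin{lemma}\label{lem:nu}
\begin{enumerate}
\item[(i)] If $e\geq1$ is odd, $\phi\in\T_\Rcal$ and $4n^e|\phi|<N$, then $\Theta(T_n^e\phi)=\Theta(T_n^e)\,\nu(\phi)$.
\item[(ii)] For every $\phi\in\T_\Rcal$ we have $\nu(\phi^p)\equiv\nu(\phi)\pmod p$.
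\item[(iii)] We have $\nu(Q_aQ_b)=0$ for distinct $a,b\in\{1\}\cup\Rcal$. For $r\in\Rcal$,
\[
 \nu(Q_r^2)=\begin{cases}2r^2&\text{if }\chi_r=1,\\ 2(r^2-1)&\text{if }\chi_r=-1.\end{cases}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By linearity we may take $\phi=T_{m^2}$. By \eqref{eq:hecke}, $T_n^e$ is an integral combination of operators $T_{n'}$ with $n'=n^e/d^2$. Such an $n'$ is prime to $m$, and $nn'$ is a square because $e$ is odd. Hence, for $r\in\Rcal$ and $u\mid N$, the number $-4Nn'/u^2$ is a unit at $r$ with Legendre symbol $\chi_r$. Lemma \ref{lem:trace}, together with \eqref{eq:H} applied at each prime factor of $m$ in turn, gives
\[
 \Theta(T_{n'}T_{m^2})=\Theta(T_{n'm^2})=\Theta(T_{n'})\,\nu(T_{m^2}).
\]

(ii) The elements
\[
 P_m:=\prod_{r^j\parallel m}\big(T_{r^{2j}}-rT_{r^{2j-2}}\big)
\]
form another basis of $\T_\Rcal$. Since $\sigma(r^j)-r\sigma(r^{j-1})=1$, we have
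\begin{equation}\label{eq:nuP}
 \nu(P_m)=\prod_{r\mid m}(1-\chi_r).
\end{equation}
Write formally $T_r=\alpha+\beta$ with $\alpha\beta=r$. Then $P_{r^j}=\alpha^{2j}+\beta^{2j}$ for $j\geq1$, and the binomial theorem gives $P_m^p\equiv P_{m^p}\pmod{p\T_\Rcal}$. So if $\phi=\sum b_mP_m$, then $\phi^p\equiv\sum b_mP_{m^p}$. The claim follows, because $\nu(P_{m^p})=\nu(P_m)$ by \eqref{eq:nuP}.

(iii) We have $Q_r=P_r-(1-\chi_r)$, so $\nu(Q_r)=0$. Orthogonality follows from the multiplicativity of $\nu$. Moreover $P_r^2=P_{r^2}+2r^2$, and hence
\[
 \nu(Q_r^2)=(1-\chi_r)+2r^2-(1-\chi_r)^2.\qedhere
\]
\end{proof}

\subsection{A lower bound for the number of eigensystems}

\begin{proposition}\label{prop:key}
Let $n$ be prime to $N$ and divisible by $p$, let $k\geq0$, and suppose that
\begin{equation}\label{eq:nonvanishing}
 \Theta(T_n^{p^k})\not\equiv0\pmod{p^{k+1}}.
\end{equation}
Let $\Rcal$ be a non-empty set of primes $r\nmid2Nn$, each of which satisfies
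\begin{enumerate}
\item[(a)] $\chi_r=1$ or $r^2\not\equiv1\pmod p$;
\item[(b)] $4(nr^4)^{p^k}<N$.
\end{enumerate}
Then $\#\Sigma\geq\#\Rcal+1$. In particular $\gamma_p(N)\geq\#\Rcal$.
\end{proposition}

\begin{proof}
Suppose that $\#\Sigma\leq\#\Rcal$. By Lemma \ref{lem:sigma}(iii) there are integers $b_a$, for $a\in\{1\}\cup\Rcal$, not all divisible by $p$, such that $\phi=\sum b_aQ_a$ is killed by every $\lambda\in\Sigma$. Choose $a$ with $p\nmid b_a$, and put $\psi=\phi\,Q_a$. By Lemma \ref{lem:nu}(iii) and condition (a), the integer $\nu(\psi)=b_a\nu(Q_a^2)$ is prime to $p$. By Lemma \ref{lem:nu}(ii), so is $\nu(\psi^{p^k})$.

We have $|\psi|\leq(\max\Rcal)^4$, and $p^k$ is odd. By (b), Lemma \ref{lem:nu}(i) applies and gives
\[
 \Theta\big((T_n\psi)^{p^k}\big)=\Theta(T_n^{p^k})\,\nu(\psi^{p^k})\not\equiv0\pmod{p^{k+1}}.
\]
On the other hand, every $\lambda\in\Sigma$ kills $T_n\psi$, so the left hand side is divisible by $p^{k+1}$ by Lemma \ref{lem:power}. This is a contradiction. The last assertion follows from Lemma \ref{lem:sigma}(i).
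\end{proof}

\section{Squarefree levels and towers}

In this section we apply Proposition \ref{prop:key} with $n=p$.

\begin{proof}[Proof of Theorem \ref{thm:elementary}]
(i) Let $N>1$ be squarefree, and suppose that there is a prime $r\nmid2Np$ with $r^2\not\equiv1\pmod p$ and $4pr^4<N$. If there were no ordinary newform of level $N$, then Lemma \ref{lem:sigma}(ii) would give $\Sigma=\{\bar\sigma\}$ and $c(\bar\sigma)=1$. Lemma \ref{lem:power} would then give $\Theta(T_p)\equiv1\pmod p$. But then Proposition \ref{prop:key}, with $k=0$ and $\Rcal=\{r\}$, shows that $\#\Sigma\geq2$, a contradiction.

If $N$ is a prime greater than $324\,p$, we can take $r=3$, since $p\geq5$. In general, consider
\begin{equation}\label{eq:R}
 \Rcal=\{r\text{ prime}:\ r\equiv2\bmod p,\ \ r\nmid2N,\ \ 4pr^4<N\}.
\end{equation}
Its elements satisfy $r^2\not\equiv1\pmod p$. Since $N$ has $O(\log N)$ prime factors, the prime number theorem modulo $p$ gives $\#\Rcal\gg N^{1/4}/\log N$ for large $N$. In particular $\Rcal$ is not empty.

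(ii) For squarefree $N$, only the term $u=1$ contributes in Lemma \ref{lem:trace}. Indeed, $4Np/u^2$ is not an integer if $u$ has an odd prime factor, and it is congruent to $2$ modulo $4$ if $u=2$. Thus $\Theta(T_p)=\frac12H(4Np)$. Now $H(4Np)$ is $1$, $2$ or $4$ times the class number of $\Q(\sqrt{-Np})$, so \eqref{eq:nonvanishing} holds with $n=p$ and $k=0$. With $\Rcal$ as in \eqref{eq:R}, Proposition \ref{prop:key} shows that $\Sigma$ has at least $\#\Rcal$ elements other than $\bar\sigma$. By Lemma \ref{lem:sigma}(ii), each of them is the reduction of an ordinary newform of level $N$.

(iii) By \eqref{eq:old} it is enough to treat $N=q^{2j+1}$ with $j$ large. The order of discriminant $-4pq$ is maximal and ramified at $q$, so Lemma \ref{lem:trace} and \eqref{eq:H} give
\[
 2\Theta(T_p)=H(4pq\cdot q^{2j})-H(4pq\cdot q^{2j-2})=q^jH(4pq).
\]
The $p$-adic valuation $k$ of this non-zero integer does not depend on $j$.

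Suppose that $4p^{p^k}<N$. Applying \eqref{eq:H} at the ramified prime $p$, we find $\Theta(T_{p^{2i+1}})=\sigma(p^i)\,\Theta(T_p)$ whenever $2i+1\leq p^k$. The element $T_p^{p^k}$ is an integral combination of these $T_{p^{2i+1}}$, in which the top coefficient is $1$ and the others are divisible by $p$. Hence
\[
 \Theta(T_p^{p^k})\in(1+p\Z)\,\Theta(T_p),
\]
and \eqref{eq:nonvanishing} holds with $n=p$. Take for $\Rcal$ the set of odd primes that split in $\Q(\sqrt{-pq})$ and satisfy $4(pr^4)^{p^k}<N$. For large $j$, Proposition \ref{prop:key} yields
\[
 \gamma_p(N)\ \geq\ \#\Rcal\ \gg_{p,q}\ N^{1/(4p^k)}/\log N.\qedhere
\]
\end{proof}

\section{Galois representations and the growth of the $p$-rank}

For a general prime level we have no control on the power of $p$ dividing the class numbers in Lemma \ref{lem:trace}. We therefore verify \eqref{eq:nonvanishing} on the spectral side.

\subsection{The least prime in the Chebotarev theorem}

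Cureton and Thorner \cite{CT} and Liu \cite[Theorem 17.1]{Liu}, extending \cite{OpenAI}, prove that there is an absolute constant $\delta>0$ such that no Dedekind zeta function vanishes in the half-plane $\mathrm{Re}(s)>1-\delta$. Frei, Sofos and Widmer \cite[\S1]{FSW} derive an effective Chebotarev theorem from such a half-plane. Together these results give the following statement, which Lagarias and Odlyzko \cite{LO} had proved under the generalized Riemann hypothesis.

\begin{theorem}[\cite{CT,Liu,FSW}]\label{thm:cheb}
There is an absolute constant $A$ with the following property. Let $L/\Q$ be a finite Galois extension with absolute discriminant $d_L$. Then every conjugacy class of $\Gal(L/\Q)$ is the Frobenius class of an unramified prime $\ell\leq A(\log3d_L)^A$.
\end{theorem}

\begin{corollary}\label{cor:cheb}
Let $M\geq1$, and let $L/\Q$ be Galois of degree $m$ and unramified at the primes not dividing $M$. Then every conjugacy class of $\Gal(L/\Q)$ is the Frobenius class of a prime $\ell\nmid2M$ with
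\[
 \log\ell\ \ll\ \log(2m)+\log\log(3M).
\]
The implied constant is absolute.
\end{corollary}

\begin{proof}
Let $M'$ be the product of the primes dividing $2M$, and let $L'=L(\sqrt{M'})$. The primes that ramify in $L'$ are exactly those dividing $M'$. Hensel's bound \cite[Proposition 6]{Serre81} gives $\log d_{L'}\leq2m\log(2mM')$. Now apply Theorem \ref{thm:cheb} to a class of $\Gal(L'/\Q)$ lying above the given one.
\end{proof}

\subsection{Prime level}

\paragraph{Notation:} In this subsection $N$ is a large prime.

\begin{lemma}\label{lem:mazur}
We have $c(\bar\sigma)\geq1$, with equality if $N\not\equiv1\pmod p$. In particular $\Sigma$ is not empty.
\end{lemma}

\begin{proof}
Suppose that $\lambda_i=\bar\sigma$. The residual Galois representation of the newform $f_i$ is then reducible. By Mazur \cite[Chapter II, Propositions 14.1 and 9.7]{Mazur}, the corresponding maximal ideal of the Hecke algebra of $J_0(N)$ contains the Eisenstein ideal, and its residue characteristic $p$ divides $N-1$. The Eisenstein ideal contains $1+W$ by definition, and $p$ is odd, so $w_i=-1$. Therefore $c(\bar\sigma)=1+\#\{i:\lambda_i=\bar\sigma\}$, and the second term vanishes unless $N\equiv1\pmod p$.
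\end{proof}

To each $\lambda\in\Sigma$ is attached a semisimple representation
\[
 \rho_\lambda\colon\Gal(\overline{\Q}/\Q)\longrightarrow GL_2(\lambda(\T))\subset GL_2(\F).
\]
It is unramified outside $Np$, its determinant is the mod $p$ cyclotomic character $\omega$, and $\tr\rho_\lambda(\Frob_\ell)=\lambda(T_\ell)$ for $\ell\nmid Np$. For $\lambda=\bar\sigma$ it is $1\oplus\omega$.

\begin{lemma}\label{lem:indep}
The functions $\tr\rho_\lambda$, $\lambda\in\Sigma$, are linearly independent over $\F$.
\end{lemma}

\begin{proof}
Since $\lambda$ is ordinary, a theorem of Deligne \cite[Theorem 2.5]{Edixhoven} shows that the restriction of $\rho_\lambda$ to a decomposition group at $p$ has constituents $\omega\xi^{-1}$ and $\xi$, where $\xi$ is unramified and $\xi(\Frob_p)=\lambda(T_p)$. This also holds for $\lambda=\bar\sigma$. As $p$ is odd, $\omega$ is ramified at $p$, so $\rho_\lambda$ determines $\lambda(T_p)$ as well as the other values $\lambda(T_\ell)$. The $\rho_\lambda$ are thus pairwise non-isomorphic.

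They are two-dimensional and have the same determinant, so no two of them share an irreducible constituent over $\F$. Each constituent has multiplicity $1$ or $2$, which is non-zero in $\F$. The lemma follows from the linear independence of irreducible characters.
\end{proof}

\begin{proposition}\label{prop:prime}
Let $s=\#\Sigma$, and let $p^k$ be the largest power of $p$ that divides $c(\lambda)$ for all $\lambda\in\Sigma$. Then
\[
 \log N\ \ll\ p^k\,(s+\log\log N).
\]
\end{proposition}

\begin{proof}
Let $L$ be the number field cut out by all the $\rho_\lambda$, $\lambda\in\Sigma$. The representations in a Galois orbit of size $e$ have the same kernel, and their images lie in $GL_2(\F_{p^e})$. Hence $[L:\Q]\leq p^{4s}$. Consider the class function
\[
 \Phi\colon\Gal(L/\Q)\to\F,\qquad \Phi=\sum_{\lambda\in\Sigma}\frac{c(\lambda)}{p^k}\,\lambda(T_p)\,\tr\rho_\lambda .
\]
By the choice of $k$, at least one coefficient is non-zero in $\F$, so $\Phi\neq0$ by Lemma \ref{lem:indep}. Corollary \ref{cor:cheb}, with $M=Np$, provides a prime $\ell\nmid2Np$ such that
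\[
 \Phi(\Frob_\ell)\neq0\qquad\text{and}\qquad\log\ell\ll s+\log\log N.
\]
Put $n=p\ell$. By Lemma \ref{lem:power}, the integer $\Theta(T_n^{p^k})$ is divisible by $p^k$, and the image of $p^{-k}\Theta(T_n^{p^k})$ in $\F$ is
\[
 \sum_{\lambda\in\Sigma}\frac{c(\lambda)}{p^k}\big(\lambda(T_p)\lambda(T_\ell)\big)^{p^k}=\Phi(\Frob_\ell)^{p^k}\neq0.
\]
So \eqref{eq:nonvanishing} holds.

Next we choose $s$ distinct primes $r_1,\dots,r_s$ that do not divide $2Nn$ and that split in $\Q(\sqrt{-Nn})$. We do so one at a time, applying Corollary \ref{cor:cheb} to this quadratic field with $M=2Nn\,r_1\cdots r_{j-1}$. The largest of these primes, $R$, satisfies
\[
 \log R\ \ll\ \log\big(\log(6Nn)+s\log R\big).
\]
Together with the bound on $\ell$, this implies $\log R\ll s+\log\log N$.

The set $\Rcal=\{r_1,\dots,r_s\}$ satisfies condition (a) of Proposition \ref{prop:key}, but the conclusion of that proposition fails, because $\#\Sigma=s$. Condition (b) must therefore fail, which means that
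\[
 N\ \leq\ 4\,(p\ell R^4)^{p^k}.
\]
Taking logarithms completes the proof.
\end{proof}

\subsection{Arbitrary level}

All that is left is to combine the prime case with the count of oldforms.

\begin{proof}[Proof of Theorem \ref{thm:main}]
First let $N$ be a large prime, and keep the notation of Proposition \ref{prop:prime}. We have $s\geq1$ by Lemma \ref{lem:mazur}, and $|c(\lambda)|\geq p^k$ for every $\lambda\in\Sigma$. Lemma \ref{lem:sigma}(i) then gives $sp^k\leq\gamma_p(N)+1$, so that
\[
 \log N\ \ll\ (\gamma_p(N)+1)\log\log N.
\]
Hence there are $c_0>0$ and $P_0\geq17$, depending only on $p$, such that
\begin{equation}\label{eq:primebound}
 \gamma_p(P)\ \geq\ c_0\,\frac{\log P}{\log\log P}\qquad\text{for all primes }P\geq P_0,\ P\neq p.
\end{equation}
If $N\not\equiv1\pmod p$, then $c(\bar\sigma)=1$, so $k=0$, and Proposition \ref{prop:prime} gives $s\gg\log N$. The $s-1$ elements of $\Sigma$ other than $\bar\sigma$ come from ordinary newforms, and their Galois representations are pairwise non-isomorphic by Lemma \ref{lem:indep}. This proves the second assertion of the theorem.

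Now let $N$ be any large integer prime to $p$, and let $P$ be its largest prime factor. Suppose first that $P\geq P_0$. Every form in $S_2(\Gamma_0(P))$ is new, so $\gamma_p(N)\geq\tau(N/P)\,\gamma_p(P)$ by \eqref{eq:old}. Moreover $\tau(N/P)$ is at least the number of prime factors of $N$ counted with multiplicity, and so is at least $\log N/\log P$. By \eqref{eq:primebound},
\[
 \gamma_p(N)\ \geq\ c_0\,\frac{\log N}{\log\log P}\ \geq\ c_0\,\frac{\log N}{\log\log N}.
\]
If instead $P<P_0$, then $N$ is divisible by a prime power $q^a\geq N^{1/P_0}$ with $q<P_0$. There are finitely many such $q$, so Theorem \ref{thm:elementary}(iii) shows that $\gamma_p(N)\geq\gamma_p(q^a)$ exceeds a fixed positive power of $N$ once $N$ is large. The theorem follows.
\end{proof}

\end{document}
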